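\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}

\title{Topological Regularity of Holomorphic Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a singular holomorphic foliation, of any dimension and codimension, has no singular points if its leaves are cut out by a topological submersion. We deduce that a foliation by curves, or a foliation of codimension at most two, never extends across a singular point as a topological foliation. No condition is placed on the singular set. The proof combines A'Campo's theorem on the Lefschetz number of the monodromy with a shadowing theorem for leaves which collapse into the singular set.
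\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1973, A'Campo \cite{acampo} proved that the Milnor monodromy of a holomorphic function has Lefschetz number zero at every critical point, isolated or not. Consequently, a holomorphic map which is a topological submersion is a holomorphic submersion; compare \cite{cheniotle}. Does the same hold for foliations? That is, can a holomorphic foliation have the topology of a regular foliation near one of its singular points?

In codimension one, a negative answer can be deduced from the criterion of Mattei and Moussu \cite{matteimoussu} for the existence of a holomorphic first integral. For an isolated singularity of a vector field, one has the Milnor number, whose topological invariance was proved by Camacho, Lins Neto and Sad \cite{cls}. For non-isolated singularities in higher codimension, the results known to us require differentiability. Rib\'on and Rosas \cite[Proposition 13]{ribonrosas} show that a foliation by curves is regular wherever it extends as a $C^1$ foliation. Fern\'andez-P\'erez, Nonato Costa and Rosas \cite{fnr} prove, on threefolds and under further conditions, the $C^1$ invariance of a Milnor number attached to a compact component of the singular set.

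We remove the differentiability. In Section~\ref{sec:main}, we prove that a foliation of any dimension whose leaves are cut out by a topological submersion is regular (Theorem~\ref{thm:main}). For foliations by curves on manifolds of any dimension, and for foliations of codimension at most two, we need only that the foliation extends as a $C^0$ foliation (Theorem~\ref{thm:extension}).

A'Campo's theorem disposes of each fiber of the submersion which is not contained in the singular set. The difficulty lies in the remaining fibers. These are limits of leaves, but we have no bound on the volumes of those leaves, and so the limits might be wild cells. Section~\ref{sec:limits} produces a complex manifold of the full dimension inside one of them. There, the maximum principle yields a valuation which is compatible with the foliation, a theorem of Scanlon converts this valuation into approximate trajectories, and we show that these are shadowed by true ones.

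\section{Review of Singular Foliations}\label{sec:review}

Let $\U$ be an open subset of $\C^n$, let $1\leq k\leq n-1$, and put $q:=n-k$. A {\it singular holomorphic foliation} $\F$ of dimension $k$ is a saturated, involutive, coherent subsheaf $T\F$ of rank $k$ of the tangent sheaf. Its {\it singular set} $Z$ consists of the points where $T\F$ is not a subbundle; it is analytic, of codimension at least $2$. A {\it leaf} always means a leaf of the regular foliation on $\U-Z$. As $T\F$ is saturated, a subbundle which agrees with $T\F$ outside $Z$ agrees with it everywhere.

Our statements are local. Hence, we may assume that there is a holomorphic $k$-vector field $w=\sum_{|I|=k}w_I\partial_I$ which vanishes precisely on $Z$ and spans $\bigwedge^kT\F$ elsewhere.

\begin{defn}\label{defn:regular}
We say that $\F$ {\em extends topologically} across $p$ if, after replacing $\U$ by a suitable neighborhood of $p$, there is a homeomorphism $\U\to\R^{2k}\times\R^{2q}$ whose second component $\pi$ is constant on each leaf. The fibers $P_b:=\pi^{-1}(b)$ are the {\em plaques}.

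We say that $\F$ is {\em topologically regular} at $p$ if this can be done so that each non-empty set $P_b-Z$ is a single leaf.
\end{defn}

Note that a plaque may meet $Z$, or lie inside $Z$. By invariance of domain, each leaf is open in its plaque, and so the leaves are the connected components of the sets $P_b-Z$. Topological regularity adds only that $Z$ disconnects no plaque.

We use A'Campo's theorem in the following well-known form.

\begin{prop}\label{prop:acampo}
A holomorphic map $\rho$ from a complex manifold to $\C^q$ which is a topological submersion is a holomorphic submersion.
\end{prop}

\begin{proof}
Let $\ell$ be a non-zero linear form on $\C^q$. Then $\ell\circ\rho$ is a topological submersion, and so its Milnor fiber at any point has the cohomology of a point. The Lefschetz number of the monodromy is therefore $1$. By \cite{acampo}, it would be $0$ at a critical point. Thus, $\ell\circ d\rho$ vanishes nowhere.
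\end{proof}

\section{Leaves Which Collapse into the Singular Set}\label{sec:limits}

Throughout this section, we fix $p\in Z$ and assume:

\smallskip
\noindent $(*)$ {\it there are leaves $L_j$ such that $\operatorname{dist}(p,L_j)\to0$, and such that every accumulation point in $\U$ of a sequence of points $y_j\in L_j$ belongs to $Z$.}
\smallskip

Our goal is Theorem~\ref{thm:limit}. We first collect the tools for its proof.

\bigskip
\noindent{\bf Valued Differential Fields}
\smallskip

Call a field with a derivation and a valuation $\nu$ {\it contractive} if its residue field has characteristic $0$ and $\nu(g')\geq\nu(g)$ for all $g$. Every contractive field embeds in an existentially closed one. Scanlon \cite[Theorem 7.1]{scanlon} (see also \cite[Section 1]{rideau}) proved that the existentially closed ones eliminate quantifiers, in the language of differential rings with the relation $\nu(g)\leq\nu(h)$. He characterized them, among the non-trivially valued contractive fields, by the following properties:
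\begin{itemize}
\item the residue field is differentially closed;
\item the value group is divisible, and each value is taken by a constant;
\item if $Q$ is a differential polynomial over the valuation ring, then a zero of the reduction of $Q$, at which the linearization of the reduction is a non-zero operator, lifts to a zero of $Q$.
\end{itemize}

\begin{lem}\label{lem:transfer}
Let $E$ be a trivially valued differential subfield of a contractive field $\cK$, and let $\widehat E$ be a differential closure of $E$. Give $\mathcal P:=\bigcup_{e\geq1}\widehat E((t^{1/e}))$ the $t$-adic valuation and the coefficientwise derivation. Then a quantifier-free formula with parameters in $E$ which has a solution in $\cK$ has a solution in $\mathcal P$.
\end{lem}

\begin{proof}
The field $\mathcal P$ has the three properties above. For the third, one solves for the coefficients of the zero one at a time; each step is a non-trivial linear differential equation over $\widehat E$. Now embed $\cK$ in an existentially closed field, and apply quantifier elimination over the common substructure $E$.
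\end{proof}

\bigskip
\noindent{\bf Two Estimates}
\smallskip

The first estimate is a pointwise substitute for Nevanlinna's lemma on the logarithmic derivative. We write $d_\F h$ for the restriction of $dh$ to $T\F$, and use Euclidean norms.

\begin{lem}\label{lem:logder}
Let $h_1,\dots,h_m$ be holomorphic germs at $p$ which vanish on $Z$, and let $0<\epsilon<1$. Then there are points $x\notin Z$, arbitrarily close to $p$, such that
$$
|d_\F h_l(x)|\leq|h_l(x)|^{1-\epsilon}\quad\text{for all } l.
$$
\end{lem}

\begin{proof}
Let $\mathbb B$ be a small closed ball about $p$, of radius $r$, on which $|w|\leq1$. Put $H:=\epsilon^{-2}\sum_l|h_l|^{2\epsilon}$. By $(*)$, there are a leaf $L$ and a point $y\in L$ such that $|y-p|^2<r^2/4$ and $H<r^2/4$ on $\overline L\cap\mathbb B$. Choose $\eta>0$ with $\eta\log|w(y)|>-r^2/4$. The function
$$
H(x)+\eta\log|w(x)|-|x-p|^2
$$
on $\overline L\cap\mathbb B$ is greater than $-r^2/2$ at $y$, is less than $-3r^2/4$ on $\partial\mathbb B$, and is $-\infty$ on $Z$. Hence, it attains its maximum at an interior point $x\notin Z$ of $\mathbb B$. Since $\overline L-Z$ is a union of leaves, $x$ is a local maximum on its own leaf.

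Let $\gamma$ be a holomorphic curve in this leaf, with $\gamma(0)=x$ and $|\gamma'(0)|=1$. For each term of our function, consider its mean along $\gamma$ over the circle of radius $\varrho$, minus its value at $x$. For $|x-p|^2$, this is $\varrho^2+o(\varrho^2)$. For $|h_l|^{2\epsilon}$ and $\log|w|$, it is non-negative, by subharmonicity. Therefore, for each $\epsilon^{-2}|h_l|^{2\epsilon}$, it is at most $\varrho^2+o(\varrho^2)$. If $h_l(x)\neq0$, this says that $|h_l(x)|^{2\epsilon-2}|(h_l\circ\gamma)'(0)|^2\leq1$. If $h_l(x)=0$, it forces $(h_l\circ\gamma)'(0)=0$.
\end{proof}

The second estimate is proved by freezing coefficients, as in the theory of operators of constant strength \cite[Chapter XIII]{hormander}. What matters is that it is independent of the size of the coefficients.

\begin{lem}\label{lem:linear}
Given $n$, $\sigma\in\R$ and $\kappa>0$, there are $\eta,M>0$ with the following property. Suppose that the roots $\lambda_1,\dots,\lambda_n$ of $\lambda^n+\sum_{j<n}c_j^0\lambda^j$ satisfy
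$$
|\re\lambda_l-\sigma|\geq\kappa(1+|\lambda_l|).
$$
Let $c_j$ be continuous functions on a closed subinterval of $[-1,1]$ such that $|c_j-c_j^0|\leq\eta|c_j^0|$. Then $\partial^n+\sum_{j<n}c_j\partial^j$ has a linear right inverse $g\mapsto y$, defined on continuous functions, such that $\|y^{(j)}\|_\infty\leq M\|g\|_\infty$ for all $j<n$.
\end{lem}

\begin{proof}
Consider measurable functions on $\R$, with the norm $\|e^{-\sigma s}g(s)\|_\infty$. Integrating from $-\infty$ or from $+\infty$, we obtain a convolution operator $I_l$ which inverts $\partial-\lambda_l$ and has norm at most $|\re\lambda_l-\sigma|^{-1}$. The commuting operators $I_l$, $\lambda_lI_l$ and $\partial I_l=1+\lambda_lI_l$ all have norm at most $1+1/\kappa$.

Put $I:=I_1\cdots I_n$. In $\partial^jI$, the derivatives may be assigned to any $j$ of the factors, and $\pm c^0_j$ is the sum of the products of $n-j$ of the roots. Hence, $\partial^jI$ and $c_j^0\partial^jI$ are bounded in terms of $n$ and $\kappa$. Extend $g$ by zero to $\R$. On the interval, our operator sends $Ig$ to $g+\sum_j(c_j-c_j^0)\partial^jIg$. For small $\eta$, a Neumann series finishes the proof.
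\end{proof}

\bigskip
\noindent{\bf Shadowing}
\smallskip

Let $\cO$ be the ring of holomorphic germs at $p$. A finitely generated $\cO$-algebra $A=\cO[u_1,\dots,u_m]/\mathfrak q$ determines an analytic set $V_A\subseteq\mathcal W\times\C^m$, where $\mathcal W$ is a small neighborhood of $p$, which we shrink as needed. We recall two standard facts, for domains $A\subseteq A'$ of this kind. A non-zero element of $A$ is non-zero at points of $V_A$ over every neighborhood of $p$ (the Nullstellensatz). The image of $V_{A'}\to V_A$ contains the set where some non-zero element of $A$ does not vanish (Chevalley's theorem).

\begin{thm}\label{thm:limit}
Assume $(*)$, and let $\pi$ be a continuous map from $\U$ to a Hausdorff space which is constant on each leaf. Then every neighborhood of $p$ contains a non-empty, $k$-dimensional, locally closed complex submanifold $S\subseteq Z$ on which $\pi$ is constant.
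\end{thm}

\begin{proof}
{\it Step 1: a valuation.} Consider the directed set of triples $\iota$ consisting of a finite set of germs vanishing on $Z$, a number $\epsilon\in(0,1)$, and a neighborhood of $p$. For each $\iota$, choose a point $x_\iota$ in that neighborhood, as in Lemma~\ref{lem:logder}. Fix an ultrafilter which contains all of the tails of this directed set, and take limits along it.

After permuting the coordinates, we may assume that $a:=w_{\{1,\dots,k\}}$ is a component of $w$ of largest modulus at almost all $x_\iota$. The numbers $t_\iota:=|a(x_\iota)|$ are positive and tend to $0$. For $i\leq k$, let $D_i$ be the meromorphic vector field tangent to $\F$ whose first $k$ components are those of $\partial/\partial x_i$. Its other components have the form $\pm w_I/a$. Thus, $D_i$ is a derivation of $\cO[1/a]$, and its length is bounded at the points $x_\iota$.

For a family $c=(c_\iota)$ of complex numbers, let
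$$
v(c):=\lim\frac{\log|c_\iota|}{\log t_\iota}\in[-\infty,\infty].
$$
The families with $v>-\infty$, modulo those with $v=\infty$, form a field $\K$ with a real valuation; this is Robinson's construction \cite{robinson}. Let $\K^\circ$ be the valuation ring. For $g\in\cO[1/a]$, let $v(g)$ be the value of the family $g(x_\iota)$. Then $v\geq0$ on $\cO$, $v(a)=1$, and $v(w_I)\geq1$ for all $I$. Moreover,
\begin{equation}\label{eq:monotone}
v(D_ig)\geq v(g).
\end{equation}
Indeed, if $g\in\cO$ vanishes on $Z$, then $v(D_ig)\geq(1-\epsilon)v(g)$ for every $\epsilon$. Any element of $\cO[1/a]$ is the quotient of such a germ by a power of $a$, and the quotient rule gives \eqref{eq:monotone}.

Let $R$ be the localization of the ring $\{g\in\cO[1/a]:v(g)\geq0\}$ at the prime ideal $\{v>0\}$. The inequality \eqref{eq:monotone} holds on $R$, and so the $D_i$ act on $R$ and on its residue field.

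\smallskip
{\it Step 2: vector fields over $Z$.} Let $E_j$ be the subfield of the residue field of $R$ generated by the images of $\cO$ and of the iterated $D_i$-derivatives of the coordinates of order at most $j$. By the chain rule, $D_iE_j\subseteq E_{j+1}$. Since $R$ and $\cO$ have the same fraction field, the dimension inequality \cite[Theorem 15.5]{matsumura} bounds the transcendence degree of $E_j$ over $E_0$ by $n$. Hence, some $E:=E_{j+1}$ is algebraic over $E_j$. Differentiating minimal polynomials, we see that $E$ is stable under the $D_i$.

Let $\tilde u_1,\dots,\tilde u_{m-1}\in R$ be the derivatives of the coordinates of order at most $j+1$. Let $\tilde u_m\in R$ be the inverse of an element of $\cO[\tilde u_1,\dots,\tilde u_{m-1}]$ whose residue is a common denominator for the residues of the $D_i\tilde u_l$. For $g\in\cO[u]=\cO[u_1,\dots,u_m]$, write $\tilde g:=g(x,\tilde u)\in R$. Put
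$$
\mathfrak q:=\{g:v(\tilde g)>0\},\qquad A:=\cO[u]/\mathfrak q,\qquad V:=V_A.
$$
Then $A$ is a domain with fraction field $E$, and is stable under the $D_i$. As the $w_I$ lie in $\mathfrak q$, we have $V\subseteq Z\times\C^m$.

Choose vector fields $\delta_i$ in the variables $(x,u)$, with coefficients in $\cO[u]$, which induce the $D_i$ on $A$. Their flows preserve $V$. We write $\pi$ also for the composition of $\pi$ with the projection $V\to Z$, and we shall prove:

\smallskip
\noindent $(\dagger)$ {\it for each $i$, there is a non-zero $e_i\in A$ such that $\pi$ is locally constant along the trajectories of $\delta_i$ in $V\cap\{e_i\neq0\}$.}
\smallskip

This implies the theorem. For, take a point of $V$ at which $e_1\cdots e_k\neq0$, and apply the flows of $\delta_1,\dots,\delta_k$ in succession, for small complex times $s_1,\dots,s_k$. The value of $\pi$ does not change, while the first $k$ coordinates increase by $(s_1,\dots,s_k)$. Thus, the resulting points project to a $k$-dimensional holomorphic graph $S\subseteq Z$.

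From now on, we fix $i$, and write $D$ and $\delta$ for $D_i$ and $\delta_i$.

\smallskip
{\it Step 3: a formal trajectory near $V$.} At the points $(x_\iota,\tilde u(x_\iota))$, the coordinates have $v\geq0$, while a finite set of generators of $\mathfrak q$ has $v>0$. Apply the \L ojasiewicz inequality in $\mathcal W\times\mathbb P^m$ to the union of $V$ and the hyperplane at infinity. The distance from our points to this union has $v>0$, and the distance to the hyperplane has $v=0$. Hence, there are points $z_\iota\in V$ whose Euclidean distance from $(x_\iota,\tilde u(x_\iota))$ has value at least $\epsilon$, for some rational $\epsilon>0$.

Decrease $\epsilon$ so that $v(D\tilde g-\widetilde{\delta g})\geq\epsilon$ when $g$ is one of the coordinates $x_l,u_l$. By the chain rule, this then holds for all $g\in\cO[u]$. By \eqref{eq:monotone} and induction, $v(D^j\tilde g-\widetilde{\delta^jg})\geq\epsilon$ for all $j$. The mean value inequality now gives
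\begin{equation}\label{eq:close}
v\big(D^j\tilde g(x_\iota)-\delta^jg(z_\iota)\big)\geq\epsilon\quad\text{for all } j.
\end{equation}

On $\K^\circ[[s]]$, put $\nu(\sum c_js^j):=\inf_jv(c_j)$. This is a valuation, being the limit of the Gauss valuations $\min_j(v(c_j)+jr)$ as $r\to0^+$. The fraction field $\cK$, with the derivation $d/ds$, is contractive. We have differential homomorphisms $\phi:R\to\cK$ and $\psi:A\to\cK$, given by
$$
\phi(g):=\sum_jD^jg(x_\iota)\frac{s^j}{j!},\qquad\psi(g):=\sum_j\delta^jg(z_\iota)\frac{s^j}{j!}.
$$
By \eqref{eq:monotone}, $\nu(\phi(g))=v(g)$. By \eqref{eq:close}, $\nu(\phi(\tilde g)-\psi(g))\geq\epsilon$. Thus, $\nu(\psi(g))=0$ for each non-zero $g\in A$, and $\psi$ identifies $E$ with a trivially valued differential subfield of $\cK$.

Let $z\in A^n$ be the class of $x=(x_1,\dots,x_n)$, and put $\xi:=\phi(x)-z\in\cK^n$. Then $\nu(\xi)\geq\epsilon$, where the value of a vector or matrix is the least value of its entries. For $g\in\cO$ and an integer $d$, let
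$$
g^*(\xi):=\sum_{|\alpha|<d}\frac{(\partial^\alpha g)(z)}{\alpha!}\,\xi^\alpha,
$$
in which $(\partial^\alpha g)(z)$ is the class of $\partial^\alpha g$ in $A$. We claim that
\begin{equation}\label{eq:taylor}
\nu\big(\phi(g)-g^*(\xi)\big)\geq d\epsilon.
\end{equation}
To see this, write the remainder in Taylor's formula as $\sum_{|\alpha|=d}g_\alpha(x,z)(x-z)^\alpha$, with $g_\alpha$ holomorphic near $(p,p)$. Expand this identity along $D+\delta$ at the points $(x_\iota,z_\iota)$. By the chain rule, each $g_\alpha$ expands to an element of $\K^\circ[[s]]$, and \eqref{eq:taylor} follows.

\smallskip
{\it Step 4: approximate trajectories.} Write the components of $D$ as $f=b/a$, and the Jacobian matrix of $f$ as $df=J/a^2$, where $b$ and $J$ have entries in $\cO$. Then $z'+\xi'=\phi(b)/\phi(a)$. By the cyclic vector theorem \cite{katz}, there are $G\in GL_n(\cK)$ and $c_0,\dots,c_{n-1}\in\cK$ such that
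$$
\phi(J)/\phi(a)^2=G^{-1}(CG-G').
$$
Here, $C$ is the companion matrix with ones on the superdiagonal and last row $(-c_0,\dots,-c_{n-1})$. Choose an integer $\ell\geq0$ such that $G$, $G^{-1}$ and $C$ have value at least $-\ell$. Put $N:=6\ell+5$, and choose $d$ with $d\epsilon\geq N+3$. By \eqref{eq:taylor}, $\tau:=a^*(\xi)$ has value $1$, and $(\xi,G,c)$ satisfies
\begin{equation}\label{eq:system}
\begin{gathered}
0<\nu(\tau)<\infty,\qquad\nu(\xi)\geq\epsilon\,\nu(\tau),\qquad\nu(G),\,\nu(G^{-1}),\,\nu(C)\geq-\ell\,\nu(\tau),\\
\nu\big(z'+\xi'-b^*(\xi)/\tau\big)\geq N\nu(\tau),\\
\nu\big(G^{-1}(CG-G')-J^*(\xi)/\tau^2\big)\geq N\nu(\tau).
\end{gathered}
\end{equation}

After clearing denominators, \eqref{eq:system} is a quantifier-free formula in $(\xi,G,c)$ with parameters in $E$. By Lemma~\ref{lem:transfer}, it has a solution in $\mathcal P$, which we again denote by $(\xi,G,c)$. Rescale the exponents so that $\nu(\tau)=1$. The conditions are open, and so we may truncate the series to finite sums.

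The finitely many coefficients of these sums are differentially algebraic over $E$. As in Step 2, they lie in a finitely generated $A$-algebra $A'\subseteq\widehat E$ which is stable under the derivation. We include in $A'$ the inverses of the leading coefficients of $\tau$, of $\det G$, and of the non-zero $c_j$. Choose a non-zero $e_i\in A$ such that every point of $V\cap\{e_i\neq0\}$ lifts to $V_{A'}$.

Fix such a point and a lift of it. Along the trajectory of the derivation through the lift, the elements of $A'$ become holomorphic functions of a small complex time $s$. In particular, $z(s)$ is the projection to $Z$ of the trajectory of $\delta$ through our point. To prove $(\dagger)$, we must show that $\pi(z(s))$ is constant near $s=0$.

Now let $t$ be a small positive real number, and put
$$
y(s,t):=z(s)+\xi(s,t),\qquad B(s,t):=G^{-1}(CG-G').
$$
By \eqref{eq:system} and Taylor's formula, uniformly for small $s$,
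\begin{equation}\label{eq:approx}
\begin{gathered}
y-z=O(t^\epsilon),\qquad|a(y)|\asymp t,\qquad G,\,G^{-1},\,C=O(t^{-\ell}),\\
y'-f(y)=O(t^N),\qquad B-df(y)=O(t^N).
\end{gathered}
\end{equation}
As the leading coefficients of the non-zero $c_j$ do not vanish, we also have
\begin{equation}\label{eq:frozen}
|c_j(s,t)-c_j(s_0,t)|\leq\text{const}\cdot|s-s_0|\,|c_j(s_0,t)|.
\end{equation}

\smallskip
{\it Step 5: true trajectories.} The Newton polygon of $\lambda^n+\sum c_j(s_0,t)\lambda^j$ is independent of $s_0$. Its non-zero roots are asymptotic to monomials $\mu t^\gamma$, where the finitely many numbers $\mu\neq0$ are roots of the edge polynomials and vary continuously with $s_0$. Fix $\theta\in\R$ such that $\re(e^{\sqrt{-1}\theta}\mu)\neq0$ for all of these $\mu$ when $s_0=0$, and hence when $s_0$ is small. This excludes only finitely many directions.

Fix a small $s_0$, and restrict $s$ to the segment $s_0+e^{\sqrt{-1}\theta}[-r,r]$. Passing to the real parameter multiplies the roots by $e^{\sqrt{-1}\theta}$. As $t\to0$, each root then either stays bounded, or tends to infinity with real part comparable to its modulus. Thus, the roots satisfy the hypothesis of Lemma~\ref{lem:linear}, with $\sigma$ and $\kappa$ independent of small $t$. By \eqref{eq:frozen}, the lemma applies for some $r>0$ which is independent of $t$.

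On this segment, we can solve $\zeta'-C\zeta=g$, linearly in $g$, with $\|\zeta\|=O(t^{-\ell})\|g\|$. Indeed, first set $\zeta_n=0$ and solve the first $n-1$ equations by integration. This leaves an error $O(t^{-\ell})\|g\|$ in the last equation only, and Lemma~\ref{lem:linear} removes it. The substitution $\zeta=G\omega$ now gives a right inverse $\mathcal S$ of $\omega\mapsto\omega'-B\omega$, of norm $O(t^{-3\ell})$.

The path $y+\omega$ satisfies $x'=f(x)$ provided that
$$
\omega=\mathcal S\big(f(y+\omega)-y'-B\omega\big).
$$
On the ball $\|\omega\|\leq t^{3\ell+4}$, we have $|a(y+\omega)|\asymp t$, and so the second derivatives of $f$ are $O(t^{-3})$. By \eqref{eq:approx}, the right-hand side has Lipschitz constant $O(t)$ on this ball, and its value at $\omega=0$ is $O(t^{3\ell+5})$. Hence, it has a fixed point for every small $t$.

The resulting path avoids $Z$ and is tangent to $\F$, so $\pi$ is constant on it. These paths converge uniformly to $z(s)$ as $t\to0$. Therefore, $\pi(z(s))$ is constant on the segment. This holds for every small $s_0$, and for two fixed independent directions $\theta$. It follows that $\pi(z(s))$ is constant near $s=0$, which proves $(\dagger)$.
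\end{proof}

\begin{rem}
Step 5 belongs to the classical family of results which realize formal solutions of singularly perturbed equations by true solutions; see \cite{wasow}. Scanlon's theorem is needed because the valuation of Step 1 need not be discrete, and so does not itself supply a finite expansion in a parameter.
\end{rem}

\section{Topological Regularity}\label{sec:main}

We can now answer the question from the introduction.

\begin{thm}\label{thm:main}
Let $\F$ be a singular holomorphic foliation, of any dimension and codimension. If $\F$ is topologically regular at $p$, then $p$ is not a singular point of $\F$.
\end{thm}

\begin{proof}
Let $\U$ and $\pi$ be as in Definition~\ref{defn:regular}. We first show that $Z$ is a union of plaques.

Let $y\notin Z$, and let $T$ be a small holomorphic transversal to $\F$ at $y$. Take a flow box at $y$ and, inside it, a neighborhood of $y$ which corresponds to a product of balls in $\R^{2k}\times\R^{2q}$. Each fiber of $\pi$ in this neighborhood is connected, and the local leaves of the flow box are open in it; hence, it lies in a single local leaf. Thus, after shrinking $T$, the map $\pi|_T$ is injective, and so is a homeomorphism onto an open set. Consider the topological submersion
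$$
\rho:=(\pi|_T)^{-1}\circ\pi:\ \pi^{-1}(\pi(T))\longrightarrow T.
$$
A point $x\notin Z$ of its domain lies on the same leaf as $\rho(x)$. Holonomy along a path in this leaf gives a holomorphic map from a neighborhood of $x$ to $T$ which preserves $\pi$, and which therefore equals $\rho$. So $\rho$ is holomorphic outside $Z$ and, being continuous, is holomorphic everywhere. By Proposition~\ref{prop:acampo}, $\ker d\rho$ is a subbundle. It agrees with $T\F$ outside $Z$. Hence, the plaque through $y$ does not meet $Z$.

Suppose now that $p\in Z$. Then the plaque through $p$ lies in $Z$, and the plaques through a sequence of regular points tending to $p$ are leaves which satisfy $(*)$. Theorem~\ref{thm:limit} gives a $k$-dimensional complex manifold $S\subseteq Z$ which is contained in some plaque $P_b$. By invariance of domain, $S$ is open in $P_b$. Thus, there is a coordinate polydisk $W=\Delta^k\times\Delta^q$, relatively compact in $\U$ and centered at a point of $S$, such that $P_b\cap\overline W=\overline{\Delta^k}\times\{0\}$.

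The group $H_{2q}(W,W-P_b)$ is infinite cyclic, and is generated by any slice $\{s\}\times\Delta^q$. The map $\pi$ sends it onto $H_{2q}(\R^{2q},\R^{2q}-\{b\})$, since $W$ contains a product neighborhood of its center. Hence, the restriction of $\pi$ to each slice has degree $\pm1$ over $b$. It has the same degree over each point $b'$ of a small ball about $b$ which is disjoint from $\pi(\overline{\Delta^k}\times\partial\Delta^q)$.

Suppose that such a plaque $P_{b'}$ is a leaf. Then $P_{b'}\cap W$ is a complex manifold which is proper over $\Delta^k$, and so is a branched covering of $\Delta^k$. Since $P_{b'}$ is connected, its complex co-orientation agrees, up to a global sign, with the one given by $\pi$. Thus, the number of sheets is the absolute value of the degree above, and $P_{b'}\cap W$ is the graph of a holomorphic map $\Delta^k\to\Delta^q$.

Every regular point near the center of $W$ lies on such a graph. By Cauchy's inequality, the tangent planes of $\F$ at these points are the graphs of uniformly bounded linear maps $\C^k\to\C^q$. The matrix of these maps extends holomorphically across $Z$. Therefore, $T\F$ is a subbundle at the center of $W$. This is a contradiction, since the center lies in $Z$.
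\end{proof}

For foliations by curves, and in small codimension, the condition that $Z$ disconnects no plaque is automatic.

\begin{thm}\label{thm:extension}
Suppose that $k=1$ or $q\leq2$. If $\F$ extends topologically across $p$, then $p$ is not a singular point of $\F$.
\end{thm}

\begin{proof}
Let $L$ be a leaf, and let $P$ be its plaque. Then $L$ is a closed complex submanifold of $\U-Z$, and its frontier in $P$ lies in $Z$. By Theorem~\ref{thm:main}, it is enough to show that $L$ is dense in $P$.

\smallskip
Suppose that $q\leq2$, so that $\dim Z\leq k$. A $k$-dimensional complex manifold contained in $Z\cap P$ is open in $P$, and so is disjoint from $\overline L$. In particular, $\overline L$ contains no $k$-dimensional component of $Z$. Under this condition, the theorem of Thullen, Remmert and Stein \cite{remmertstein} says that $\overline L$ is analytic. Hence, $\overline L\cap Z$ has real dimension at most $2k-2$, and its complement in $P$ is connected. As $L$ is open and closed in this complement, $\overline L=P$.

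\smallskip
Suppose that $k=1$. Replacing $\R^2$ by the unit disk from the outset, we may assume that $P$ is the interior of a closed topological disk $\overline P$ in the domain of $w$. Choose a component $h$ of $w$ which is not identically zero on $L$.

Let $\Omega\subseteq P$ be the inside of a Jordan curve in $L$ on which $h\neq0$. Over a small punctured disk $\Delta^*$, the map $h:\Omega\cap L\to\C$ is proper, and so has finite degree. The symmetric functions of a coordinate on its fibers are bounded, and extend over $0$. Hence, each coordinate has only finitely many limit values as $h\to0$, and the frontier of $L$ in $\Omega$ is finite. It follows that $\Omega-L$ is finite. Each point of $\Omega-L$ is an annular end of $L$ at which $h$ tends to $0$, and so is conformally a puncture.

The union $\widehat L$ of $L$ and all such $\Omega$ is therefore a simply connected Riemann surface, open in $P$, on which the coordinates are bounded and holomorphic, and $L$ is dense in it. Let $x:\Delta\to\widehat L$ be a uniformization. By the theorems of Fatou and of F.~and M.~Riesz, almost every radial limit of $x$ exists and has $h\neq0$. These limits lie on the frontier of $\widehat L$ in $\overline P$, and hence on the circle $\partial P$.

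The images of the radii are disjoint in $P$, apart from their initial point. Thus, the radial limits are weakly monotone for the cyclic orders, and so have one-sided limits at every point of $\partial\Delta$. By Lindel\"of's theorem, the boundary values of a bounded holomorphic function have no jumps (see \cite[Chapter II]{garnett}). Consequently, $x$ extends continuously to $\overline\Delta$, with $x(\partial\Delta)\subseteq\partial P$. Hence, $\widehat L$ is closed in $P$, and $\widehat L=P$.
\end{proof}

In the definition of topological equivalence, one usually requires that singular points go to singular points. This requirement can now be dropped.

\begin{cor}
Let $\F$ and $\F'$ be singular holomorphic foliations by curves, or of the same codimension $q\leq2$, on complex manifolds $X$ and $X'$, with singular sets $Z$ and $Z'$. Let $g:X\to X'$ be a homeomorphism which identifies the restrictions of the two foliations to $X-(Z\cup g^{-1}(Z'))$ and its image. Then $g(Z)=Z'$.
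\end{cor}

\begin{proof}
If $g(p)\notin Z'$, then a flow box at $g(p)$ shows that $\F$ extends topologically across $p$, and so $p\notin Z$. The same argument applies to $g^{-1}$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:extension} covers all foliations on manifolds of dimension at most $4$. When $k\geq2$ and $q\geq3$, we do not know whether a foliation which extends topologically across a point must be topologically regular there. By Theorem~\ref{thm:main}, a counterexample would need a singular set which disconnects some plaque in every product neighborhood of each of its points.
\end{rem}

\section{Examples}\label{sec:examples}

Our two examples indicate why simpler arguments do not suffice.

\begin{exm}
The real analytic vector field $x_2^2\,\partial_1-x_1^2\,\partial_2$ on $\R^2$ has an isolated zero, across which its line field does not extend. Nevertheless, its first integral $x_1^3+x_2^3$ becomes a linear form under the homeomorphism $(x_1,x_2)\mapsto(x_1^3,x_2^3)$. Thus, Theorem~\ref{thm:extension} is false over $\R$.

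Over $\C$, non-isolated singularities need not carry a local index. The vector field $x_1\partial_1-x_2\partial_2$ on $\C^3$ vanishes along the $x_3$-axis, but is a limit of the nowhere-vanishing fields $x_1\partial_1-x_2\partial_2+c\,\partial_3$. More generally, if $n\geq3$, the line field of a foliation by curves is null-homotopic on a small sphere linking a codimension-two component of $Z$, because $\pi_3(\mathbb P^{n-1})=0$.
\end{exm}

\begin{exm}
Let $g$ be holomorphic near the closed unit disk, and consider the foliation defined, for $|x_1|<1/2$, by
$$
x_3\,\partial_1+(x_2-g(x_1))\,\partial_2.
$$
Its singular set is the curve $Z=\{x_3=0,\ x_2=g(x_1)\}$. In the plane $x_3=t>0$, we have the leaf
$$
x_2=\frac1t\int_{x_1}^{1}e^{(x_1-u)/t}g(u)\,du.
$$
These leaves converge to $Z$ as $t\to0$. Hence, $(*)$ holds, and the manifold $S$ of Theorem~\ref{thm:limit} is an open subset of $Z$.

The approximate trajectories here are the truncations of the series $x_2=\sum_jg^{(j)}(x_1)t^j$, which diverges for general $g$. Two leaves in the plane $x_3=t$ differ by a multiple of $e^{x_1/t}$. Thus, a leaf which starts within $t^N$ of an approximate trajectory will, in general, leave it after a time of order $t\log(1/t)$, however large $N$ is. The leaf which shadows for a fixed time must be selected by integrating from the correct end, as is done in Lemma~\ref{lem:linear}.
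\end{exm}

\end{document}
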